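\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Fat sub-bundles on exotic spheres]
{Fat co-dimension $3$ sub-Riemannian structures on all exotic $7$ spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fat sub-bundle, quaternionic contact structure, exotic sphere, Liouville cobordism}
\subjclass[2020]{53C17, 58A30, 57R60, 57R17}

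\begin{abstract}
We prove that every exotic $7$ sphere carries a sub-bundle of co-dimension $3$ which is fat (strongly bracket generating), that is, a quaternionic contact structure. More generally, a closed simply connected $7$-manifold with torsion free second homology carries such a sub-bundle if and only if it is spin. We start from the standard sphere, glue in sphere bundles over the complex projective plane along highly linked $3$ spheres, and remove the superfluous homotopy by surgery.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A sub-bundle of a tangent bundle can be non-holonomic to different degrees, and one may ask which degree is possible on a given manifold. We answer this question for sub-bundles of co-dimension $3$ on the exotic $7$ spheres.

A sub-bundle $\mathcal{H}\subset T(M)$ is of {\it step $2$} if $\cH+[\cH,\cH]=T(M)$. It is {\it fat}, or {\it strongly bracket generating}, if already
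\[
\cH_x+[Y,\cH]_x=T_x(M)
\]
for every point $x$ and every section $Y$ of $\cH$ with $Y_x\neq0$. In co-dimension one this is the contact condition. A fat sub-bundle has no non-constant abnormal curves, so all its sub-Riemannian length minimizers are smooth \cite{St,Mo}. In dimension $7$ and co-dimension $3$ the fat sub-bundles are exactly the {\it quaternionic contact structures} of Biquard \cite{Bi,Du}. (We do not impose the additional integrability condition of \cite{Du}.) The model is the horizontal bundle of the Hopf fibration $S^7\to S^4$. Further closed examples are the $3$-Sasakian manifolds, and the locally flat structures with their connected sums \cite{SW}.

Bauer, Furutani and Iwasaki \cite{BFI} constructed a step $2$ sub-bundle of co-dimension $3$ on the Gromoll-Meyer sphere and asked about the other exotic $7$ spheres. Mart\'{\i}nez-Aguinaga and del Pino \cite{MP1} later proved the $h$-principle for step $2$ sub-bundles, and Disney \cite{Di} deduced that every spin $7$-manifold carries one of co-dimension $3$. These methods do not give fatness. The sub-bundle of \cite{BFI} is a connection on a linear $S^3$-bundle over $S^4$, and by Derdzi\'nski and Rigas \cite{DR} the Hopf bundle is the only such bundle with a fat connection. The convex integration of \cite{MP1} requires an ampleness property, which the fatness condition does not have. To our knowledge no exotic sphere was known to carry a fat sub-bundle of co-dimension $3$.

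We show that all exotic $7$ spheres do. The same holds for all closed $2$-connected $7$-manifolds, and a closed simply connected $7$-manifold with torsion free $H_2$ carries a fat sub-bundle of co-dimension $3$ if and only if it is spin (Theorem \ref{main}).

In $\S 2$ we prove in three steps that fat sub-bundles survive surgeries on circles and on suitable $2$ spheres. The Liouville cobordisms of Weinstein \cite{We} and of Eliashberg and Murphy \cite{EM} enter here. These surgeries alone cannot produce an exotic sphere from $S^7$. So in $\S 3$ we attach to the standard sphere pieces with a four dimensional core. Such a piece has a large positive Euler number, and the main point is that this can be compensated by linking numbers. The main theorem is stated in $\S 4$ and proved in $\S 5$.

\section{Sphere bundles and fat sub-bundles}

From now on $\cH$ has rank $4$ in a $7$-manifold $M$, and $\cQ=T(M)/\cH$. Locally we write $\cH=\ker\beta\cap\ker\gamma$ with a real one form $\beta$ and a complex one form $\gamma$. Fatness means that all non-trivial real linear combinations of $d\beta$, $\re d\gamma$, $\im d\gamma$ are non-degenerate on $\cH$. Equivalently, the $3\times3$ matrix of their wedge products on $\cH$ is definite.

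If $\cH$ is fat, these three forms span the self-dual forms of an oriented conformal structure on $\cH$. So $\cQ^*\cong\Lambda^2_+\cH^*$ is orientable and $w_2(\cQ)=w_2(\cH)$. Hence {\it $M$ is spin}.

\begin{lem}\label{criterion}
Suppose that $\cH_x$ has a complex structure $I$ such that $d\gamma$ is a non-zero $(2,0)$-form on $\cH_x$ and $d\beta(Y,IY)>0$ for $0\ne Y\in\cH_x$. Then $\cH$ is fat at $x$.
\end{lem}

\begin{proof}
Modulo $\re d\gamma$ and $\im d\gamma$ the form $d\beta$ is a positive $(1,1)$-form. For this basis the matrix of wedge products is diagonal with positive entries.
\end{proof}

\subsection{First step : Sphere bundles over almost complex $4$-manifolds}

The complex contact elements of an almost complex manifold carry a fat sub-bundle of co-dimension $2$ (see \cite{FPZ}). We use a circle bundle over this space.

Let $S$ be an almost complex $4$-manifold and $V$ its bundle of $(1,0)$-forms, with a Hermitian metric and a unitary connection $\nabla$. On the sphere bundle $\mathbb{S}(V)$ we have the tautological complex form $\gamma$ and the form $\theta=\im\langle\nabla v,v\rangle$. For a real one form $A$ on $S$ we put $\beta=\theta+A$.

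For $v\in\mathbb{S}(V)$ let $e\in V$ be a unit vector orthogonal to $v$. Let $R_v=\im\langle R^\nabla v,v\rangle$ be the curvature, and let $T_v$ be the torsion, that is, $dv$ minus the alternation of $\nabla v$. We define $\kappa\in\R$ and $t\in\C$ by
\[
R_v+dA=\kappa\, ie\wedge\bar e,\qquad T_v=t\,e\wedge\bar e\qquad\text{on the plane }\ker v.
\]

\begin{lem}\label{sphere bundle}
The sub-bundle $\ker\beta\cap\ker\gamma$ is fat where $\kappa>|t|^2$. In particular, if $d\Lambda$ tames the almost complex structure and $A=k\Lambda$, then it is fat over any given compact subset of $S$ for large $k$.
\end{lem}

\begin{proof}
Write $v=v_0\zeta_0+v_1\zeta_1$ in a unitary frame and let $Dv_0,Dv_1$ be the components of $\nabla v$. Put $e=\bar v_0\zeta_1-\bar v_1\zeta_0$ and $\sigma=v_0Dv_1-v_1Dv_0$. Then $(\sigma,e)$ is a coframe of the sub-bundle, on which
\[
d\gamma=\sigma\wedge e+t\,e\wedge\bar e=\sigma'\wedge e,\qquad
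d\beta=i\sigma\wedge\bar\sigma+\kappa\,ie\wedge\bar e,
\]
where $\sigma'=\sigma-t\bar e$. Declare $\sigma'$ and $e$ to be of type $(1,0)$. The $(1,1)$-part of $d\beta$ is $i\sigma'\wedge\bar\sigma'+(\kappa-|t|^2)\,ie\wedge\bar e$, and Lemma \ref{criterion} applies.
\end{proof}

\subsection{Second step : Neighborhoods of contact $3$-manifolds}

Let $\tau$ be a contact form on a $3$-manifold $N$. We choose a complex structure on $\ker\tau$ compatible with $d\tau$, and denote by $F$ the line bundle of $(1,0)$-forms on $\ker\tau$, extended by zero on the Reeb field. Its local unit sections $\eta$ are normalized by $d\tau=i\eta\wedge\bar\eta$. We write the points of the bundle $\C\oplus F$ as $(w,p\eta)$, fix a unitary connection on $F$ with covariant differential $Dp$, and put $\rho=|w|^2+|p|^2$. Given functions $a\geq0$ and $B>0$ of $(x,\rho)\in N\times[0,\infty)$ we consider the forms
\begin{equation}\label{collar forms}
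\beta=\tau+\im(\bar w\,dw+\bar p\,Dp),\qquad
\gamma=d(aw)+w(B\,d\rho-i\tau)-p\eta
\end{equation}
on $\C\oplus F$. We write $h=\rho+a$, and $d_N$ for the differential in $x$. Two cases are of special interest.

If $a=1$ and $B=1/2$, we call the sub-bundle defined by \eqref{collar forms} near the zero section {\it standard near $N$}.

If $a=0$, we give $N\times(0,\infty)$ the almost complex structure and metric for which
\[
\zeta=-B\,d\rho+i\tau\quad\text{and}\quad\eta
\]
form a unitary frame of $V$, and we extend the connection of $F$ by $\nabla\zeta=0$. Then $v=(w\zeta+p\eta)/\sqrt\rho$ identifies $\{\rho>0\}$ with $\mathbb{S}(V)$, and $\beta/\rho$, $-\gamma/\sqrt\rho$ become the forms of the first step with $A=\tau/\rho$.

The next lemma allows us to pass from one case to the other.

\begin{lem}\label{collar}
For each compact subset of $N$ there is $\delta>0$ such that, over this set, \eqref{collar forms} defines a fat sub-bundle at every point with $\rho\le\delta^2$ near which one of the following holds:
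\begin{itemize}
\item[(i)] $B=1/2$, \ $h>0$, \ $-h/4\le\rho\,a_\rho\le4h/3$ \ and \ $\sqrt\rho\,|d_N\log h|\le\delta$;
\item[(ii)] $a=0$, \ $\rho>0$, \ $1/2\le B\le1/\rho$ \ and \ $\sqrt\rho\,|d_N\log B|\le\delta$.
\end{itemize}
\end{lem}

\begin{proof}
All constants below are independent of $a$, $B$ and $\delta$.

(i) We calculate on $\ker\beta$, where $d\rho/2-i\tau=\bar w\,dw+\bar p\,Dp$. With $\eta'=\eta+\bar p\,dw$ we have
\begin{align*}
d\beta&=i\bigl(\eta\wedge\bar\eta+dw\wedge d\bar w+Dp\wedge\overline{Dp}\bigr)+O(\rho),\\
d\gamma&=\eta'\wedge Dp+O(\sqrt\rho)\wedge\eta+O(\sqrt\rho)\wedge\bar\eta,
\end{align*}
the errors being measured in the coframe $\eta,dw,Dp$. The equation $\gamma=0$ reads
\begin{equation}\label{graph}
L(dw)=\mu'+\mu''-w\,d_Na,
\end{equation}
where
\[
L(z)=hz+2a_\rho w\re(\bar wz),\qquad
\mu'=p\eta'-(1+a_\rho)w\bar p\,Dp,\qquad
\mu''=-a_\rho wp\,\overline{Dp}.
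\]
The real linear map $L$ is symmetric. Its eigenvalues $h$ and $h+2a_\rho|w|^2$ lie in $[h/2,4h]$. From $|a_\rho wp|\le\rho|a_\rho|/2$ we obtain, treating the two signs of $a_\rho$ separately,
\begin{equation}\label{det}
|a_\rho wp|^2\le\tfrac12\det L,\qquad |(1+a_\rho)w\bar p|\le2h.
\end{equation}

Put $m=1+|p|/h$ and $\|Y\|^2=m^2|\eta'(Y)|^2+|Dp(Y)|^2$. Since $|w\,d_Na|\le\delta h$, equation \eqref{graph} gives $|dw(Y)|\le C\|Y\|$ on $\cH=\ker\beta\cap\ker\gamma$ for small $\delta$. So $\cH$ has rank $4$ and $(m\eta',Dp)$ is a coframe of $\cH$. Let $I$ be the complex structure for which it is of type $(1,0)$. We now measure forms on $\cH$ by $\|\cdot\|$.

Since $m|p|\le2$, the form $m\eta=m\eta'-m\bar p\,dw$ is bounded. Hence
\[
m\,d\gamma=(m\eta')\wedge Dp+O(\delta),\qquad d\beta=O(1).
\]
By \eqref{graph} and \eqref{det}, for $\|Y\|=1$ and with all one forms evaluated on $Y$,
\begin{align*}
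\tfrac12d\beta(Y,IY)&=|\eta'|^2+|Dp|^2+\frac{|\mu'|^2-|\mu''|^2}{\det L}+O(\delta)\\
&\ge|\eta'|^2+\tfrac12|Dp|^2+\frac{|\mu'|^2}{4h^2}+O(\delta).
\end{align*}
As $|p\eta'|/h\le|\mu'|/h+2|Dp|$, this is at least a constant $c>0$ when $\delta$ is small. So in our coframe the pair $(d\beta,m\,d\gamma)$ is within $O(\delta)$ of a fixed compact set of pairs satisfying Lemma \ref{criterion}. Since definiteness is an open condition, $\cH$ is fat for small $\delta$.

(ii) We apply Lemma \ref{sphere bundle}. The curvature is bounded, and
\[
d(\tau/\rho)=\frac{i\zeta\wedge\bar\zeta}{2B\rho^2}+\frac{i\eta\wedge\bar\eta}{\rho},\qquad
d\zeta=d_N\log B\wedge\re\zeta+i\,d\tau .
\]
Hence $\kappa\ge1/(2\rho)-C$ and $|t|^2\le C(1+\delta^2/\rho)$. So $\kappa>|t|^2$ for small $\delta$.
\end{proof}

\begin{defn}
A {\it compactly supported Liouville cobordism} from $(N,\tau)$ to $(N',\tau')$ is a $4$-manifold $S$ with a one form $\Lambda$ such that $d\Lambda$ is symplectic and the following holds. There are compact sets $N_0\subset N$, $N_0'\subset N'$, $S_0\subset S$ and identifications $(N\setminus N_0,\tau)=(N'\setminus N_0',\tau')$ and
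\begin{equation}\label{ends}
S\setminus S_0=\bigl(N\times(-\infty,-s_0)\bigr)\cup\bigl((N\setminus N_0)\times\R\bigr)\cup\bigl(N'\times(s_0,\infty)\bigr),
\end{equation}
under which $\Lambda$ is $e^s\tau$ or $e^s\tau'$, respectively.
\end{defn}

Such cobordisms can be composed. Examples are the handles of Weinstein \cite{We}: a $1$-handle can be attached at any two points of $N$, and a $2$-handle along any Legendrian circle.

\begin{prop}\label{gluing}
Let $X$ be a compact $8$-manifold whose boundary carries a fat sub-bundle which is standard near a contact $3$-manifold $N\subset\partial X$. Let $S$ be a compactly supported Liouville cobordism from $N$, built from finitely many handles. Then one can attach to $X$ eight dimensional handles with the same cores so that the new boundary carries a fat sub-bundle. It agrees with the old one outside a small neighborhood of a compact subset of $N$.
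\end{prop}

\begin{proof}
Choose the auxiliary data on $N'$ to agree with those on $N$ outside a compact set. On $S$ choose an almost complex structure tamed by $d\Lambda$, and a metric and a unitary connection on $V$. After enlarging $N_0$, $N_0'$ and $s_0$ we may assume that on \eqref{ends} the forms $ds+i\tau$, $\eta$ are a unitary frame of $V$, and that the connection is the sum of the trivial one and that of $F$. Fix compactly supported functions $\chi_1,\chi_2:N\to[0,1]$ with $\chi_1=1$ near $N_0$ and $\chi_2=1$ near the support of $\chi_1$. We regard them also as functions on $N'$.

Let $\rho_0>0$ be small. We choose $0<\rho_1<\rho_0$ and a function $a(\rho)$ with $a=0$ for $\rho\le\rho_1$ and $a=1$ for $\rho\ge\rho_0$, such that $h=\rho+a$ satisfies
\begin{equation}\label{profile}
\rho\le h\le1+\rho,\qquad \frac\rho h-\frac14\le\rho\,(\log h)_\rho\le\frac43 .
\end{equation}
To obtain it, smooth the function $\min\{1,(2\rho/\rho_0)^{5/4}\}$ and cut it off in a region where it is much smaller than $\rho$.

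Next take $k$ so large that Lemma \ref{sphere bundle} with $A=k\Lambda$ applies over $S_0$, and that the interval $I_k=[e^{-s_0}/k,e^{s_0}/k]$ lies in $(\rho_2,\rho_1)$ for some $\rho_2>0$. Choose $B(\rho)$ with $1/2\le B\le1/\rho$ for $\rho\le\rho_0$, equal to $1/\rho$ near $I_k$ and to $1/2$ outside a compact subset of $(\rho_2,\rho_1)$. Finally add to $a$ a non-negative function supported in $[0,\rho_2)$ and positive at $0$, so small in $C^1$ that \eqref{profile} persists. Put
\[
\tilde h=h^{\chi_2}(1+\rho)^{1-\chi_2},\qquad \tilde a=\tilde h-\rho,\qquad\tilde B=\tfrac12(2B)^{\chi_1}.
\]
Both $h$ and $1+\rho$ satisfy \eqref{profile}. By the inequality of arithmetic and geometric means so does $\tilde h$, and therefore $-\tilde h/4\le\rho\,\tilde a_\rho\le4\tilde h/3$. Moreover $|d_N\log\tilde h|$ and $|d_N\log\tilde B|$ are at most $C|\log\rho|$, where $C$ depends only on $\chi_1,\chi_2$. So if $\rho_0$ is small enough, the forms \eqref{collar forms} with $\tilde a,\tilde B$ define fat sub-bundles for $\rho\le\rho_0$ over the support of $\chi_2$, both in $N$ and in $N'$. Indeed, Lemma \ref{collar} (ii) applies on the support of $\tilde B-1/2$, and (i) applies elsewhere.

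Put $\rho=e^{-s}/k$ on \eqref{ends}. This identifies $\mathbb{S}(V)$ over $S\setminus S_0$ with open subsets of the bundles $\C\oplus F$ over $N$ and $N'$, and there we use the sub-bundles just constructed. Near $S_0$ we have $\tilde a=0$, $\zeta=ds+i\tau$ and $\tau/\rho=k\Lambda$. So they extend over $S_0$ by the sub-bundle of Lemma \ref{sphere bundle}. We discard the part $\rho>\rho_0$ and add the zero section $N'$ at $s=+\infty$. For $\rho\geq\rho_0$ and outside the support of $\chi_2$ the forms are the standard ones. Hence the result can be substituted for the tube $\{\rho\le\rho_0\}$ over the support of $\chi_2$ in $\partial X$. The manifold so obtained is the boundary of the union of $X$ and the disc bundle of $V$ over the cobordism. The disc bundle over a handle is an eight dimensional handle with the same core.
\end{proof}

To apply this we must find contact $3$-manifolds in a given $(M,\cH)$.

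\begin{lem}\label{normal form}
Let $\cH$ be fat and $\Sigma\subset M$ a closed connected submanifold. Let $u$ be a nowhere zero section of $\cQ|_\Sigma$ with $\cQ/\R u$ trivial. Let $E\supset T(\Sigma)$ be a rank $3$ sub-bundle of $T(M)|_\Sigma$ which projects onto $\R u$, and suppose that the bracket $\Lambda^2\cH\to\cQ$ maps $\Lambda^2\xi$ into $\R u$, where $\xi=E\cap\cH$. Then after a $C^0$-small change near $\Sigma$, which preserves fatness, $\cH$ is standard near a contact $3$-manifold $N\supset\Sigma$ whose contact planes along $\Sigma$ are $\xi$.
\end{lem}

\begin{proof}
Define $\cH$ near $\Sigma$ by forms $\beta',\gamma'$ with $\beta'(u)=1$ and $\gamma'(u)=0$. By the Gram-Schmidt process we arrange $d\gamma'\wedge d\gamma'=0$ on $\cH$. Then $d\gamma'$ is of type $(2,0)$ for a complex structure $I$ on $\cH$. It vanishes on $\xi$, so $\xi$ is a complex line. By fatness the $(1,1)$-part of $d\beta'$ is definite. We make it positive by replacing $\gamma'$ with $\bar\gamma'$ if necessary.

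Let $N\supset\Sigma$ be tangent to $E$ along $\Sigma$. Then $\tau=\beta'|_N$ is a contact form near $\Sigma$, and we extend $I|_\xi$ to $\ker\tau$. Along $N$ the standard forms are $\beta=\tau$ and $\gamma=dw$, and on their kernel
\[
d\beta=i(\eta\wedge\bar\eta+dp\wedge d\bar p),\qquad d\gamma=\eta\wedge dp .
\]
The form $d\gamma'$ identifies a complex complement of $\xi$ in $\cH$ with $F$. So we can embed a neighborhood of the zero section of $\C\oplus F$ as a tubular neighborhood of $N$ in such a way that along $\Sigma$ the forms $\alpha=(\beta,\gamma)$ and $\alpha'=(\beta',\gamma')$ agree and $d\gamma=d\gamma'$ on $\cH$. Along $\Sigma$ all convex combinations of $d\alpha$ and $d\alpha'$ then satisfy Lemma \ref{criterion}.

We finish with a logarithmic cut-off (cf. \cite{BH}). Let $r$ be the distance from $\Sigma$. For $\ep>0$ there is a function $\chi(r)\in[0,1]$, equal to $1$ near $0$ and to $0$ for $r\ge\ep$, with $r|\chi'|\le\ep$. The differential of $\alpha'+\chi(\alpha-\alpha')$ is $(1-\chi)d\alpha'+\chi d\alpha+O(\ep)$. So its kernel is fat for small $\ep$. It remains to shrink $N$.
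\end{proof}

Note that by fatness each non-zero $Y\in\cH_x$ lies in exactly one plane $\xi$ as in the lemma, namely
\begin{equation}\label{plane}
\xi=\{Y'\in\cH_x~|~[Y,Y']\in\R u \text{ in }\cQ_x\}.
\end{equation}
In particular the lemma applies to every embedded horizontal circle, which becomes Legendrian in $N$.

\subsection{Third step : Surgery on circles and $2$ spheres}

We use the $h$-principle for horizontal curves, \cite[Theorems 1.2 and 1.4]{MP2} with the relative versions proved there. In a fat sub-bundle all immersed horizontal curves are regular, so it gives the following. Every loop is homotopic to an embedded horizontal circle. Further, consider a compact family of arcs which are immersed and horizontal near their ends, and suppose that their velocity there extends to a nowhere zero section of $\cH$ along the family. Then the family is homotopic, relative to the ends, to a family of immersed horizontal arcs.

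\begin{lem}\label{spheres}
Let $\cH$ be fat, $M$ connected, and let $w_2(\cQ)$ vanish on a given homotopy class of maps $S^2\to M$. After a $C^0$-small change preserving fatness, $\cH$ is standard near an overtwisted contact manifold $N\cong S^2\times\R$ with zero Euler class, such that $S^2\times0$ lies in the given class.
\end{lem}

\begin{proof}
{\it A sphere foliated by horizontal curves.} We apply Lemma \ref{normal form} to a contractible horizontal circle. The resulting contact manifold contains three disjoint surfaces. One is the band $\{y=z^2,\ |z|\le z_0\}$ in a neighborhood of the circle with contact structure $\ker(dz-y\,d\varphi)$. The other two are discs $\{z=0\}$ in Darboux charts with contact structure $\ker(dz+r^2d\varphi)$. The discs are foliated radially by horizontal curves. The band is foliated by the horizontal field $\partial_\varphi+z^2\partial_z$, which has a closed leaf, enters through one boundary circle and leaves through the other.

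We join these two circles to the boundaries of the discs by two annuli $[0,1]\times S^1$ with coordinates $(s,\varphi)$, so that near their boundaries the $s$-curves continue the foliations. This gives a map $f:S^2\to M$, which we choose in the given class. Since $\cH$ has rank $4$, there is no obstruction to extending a nowhere zero section over an annulus. By the $h$-principle we may assume that $\partial_sf\in\cH\setminus0$ on both annuli. The foliation of $S^2$ has one source and one sink.

{\it Variations.} Let $\alpha$ denote the projection to $\cQ$, locally a triple of one forms. Call a vector field $Y$ along an annulus a {\it variation} if it satisfies the linearized horizontality equation
\[
\partial_s\bigl(\alpha(Y)\bigr)=d\alpha(\partial_sf,Y).
\]
By fatness, $\alpha(Y)$ and the component of $Y$ along $\partial_sf$ can be prescribed arbitrarily, and they determine $Y$ locally. So variations can be cut off, and can take any value at a given point.

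Variations $Y_1,\dots,Y_l$ supported in the interior are the derivatives at $\ep=0$ of a family $f_\ep$, $\ep\in\R^l$, with $\partial_sf_\ep\in\cH\setminus 0$ and $f_\ep=f$ near the boundary. To see this, write the arcs as solutions of $\dot x=\sum c_i(s,\varphi)X_i(s,\varphi,x)$, where the $X_i$ frame $\cH$ near the graph of $f$. Each $Y_j$ comes from an infinitesimal change of the $c_i$ supported in the interior. By cutting off variations we find seven more such changes, whose effects on the end point form a basis of the tangent space for every $\varphi$. The implicit function theorem now allows us to keep the end points fixed.

{\it The transverse direction.} Put $u_0=\alpha(\partial_\varphi f)$ on the annuli. Near their boundaries $u_0$ is a non-zero multiple of the Reeb direction, with the same sign at both ends of the band. We extend it from there as such a multiple over the band and the discs, and then to a nowhere zero section $u$ of $f^*\cQ$ over $S^2$. The Euler number of $f^*\cQ/\R u$ is even by hypothesis. A change of $u$ in a small disc alters it by an arbitrary even number, so we make it zero.

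We now corrugate, as in \cite{Gr}. On each annulus take an orthonormal frame $e_1,e_2$ of $u^\perp$, and a function $R\ge0$ supported in the interior with $R>|u_0|$ on the closure of $\{u\ne u_0\}$. Take variations with $\alpha(Y_j)=Re_j$, and replace $f$ by $f_\ep$ with $\ep=(\sin n\varphi,-\cos n\varphi)/n$. Then
\[
\alpha(\partial_\varphi f)=u_0+R(e_1\cos n\varphi+e_2\sin n\varphi)+O(1/n).
\]
For large $n$ this is nowhere a non-positive multiple of $u$. So it is nowhere zero and homotopic to $u$, and we take it as our new $u$. In particular $f$ is an immersion. At each double point, one of the two preimages lies in the interior of an annulus, where it can be moved in any direction by a variation with small support. By compactness and Sard's theorem a small perturbation $f_\ep$ is an embedding. Let $\Sigma$ be its image.

{\it The contact manifold.} On the annuli we define $\xi$ by \eqref{plane} with $Y=\partial_sf$, and put $E=\xi+T(\Sigma)$. Over the band and the discs $E$ extends smoothly as the tangent bundle of the contact manifold containing them. Lemma \ref{normal form} gives $N$, which we shrink to $\Sigma\times\R$. The closed leaf bounds a disc in $\Sigma$ and the contact planes are transverse to $\Sigma$ along it, so $N$ is overtwisted. Orient $\Sigma$ by $(\partial_s,\partial_\varphi)$. Since $\tau(\partial_\varphi)>0$ on the punctured discs, we have $\xi=T(\Sigma)$ at the source and $\xi=-T(\Sigma)$ at the sink as oriented planes. So the Euler number of $\xi$ is $1-1=0$.
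\end{proof}

We need two further known results. By Eliashberg \cite{El}, a co-oriented plane field on an oriented $3$-manifold which is contact near a closed set is homotopic, relative to this set, to an overtwisted contact structure. Moreover, two contact structures are isotopic if they are homotopic with support in a connected, relatively compact open set in which both are overtwisted. By Eliashberg and Murphy \cite[Theorem 1.1]{EM}, a connected almost symplectic $4$-dimensional cobordism between non-empty closed overtwisted contact manifolds carries a Liouville cobordism structure.

\begin{lem}\label{three handle}
Let $N\cong S^2\times\R$ be overtwisted with zero Euler class. There is a compactly supported Liouville cobordism from $N$ which consists of a $1$-handle and of a $3$-handle attached along $S^2\times0$.
\end{lem}

\begin{proof}
Attach a Weinstein $1$-handle at two points on different sides of $\Sigma=S^2\times0$, away from an overtwisted disc. In the new contact manifold $N_1$ there is a circle meeting $\Sigma$ once. A regular neighborhood of their union is $S^1\times S^2$ minus a ball. The plane field extends over this ball, and we give $S^1\times S^2$ an overtwisted contact structure in the resulting homotopy class.

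Let $W$ be the cobordism from $S^1\times S^2$ to $S^3$ given by a $3$-handle along $\Sigma$. The obstruction in $\pi_2(SO(4)/U(2))=\Z$ to extending the almost complex structure over the handle is half the Euler number of the plane field on $\Sigma$, so it vanishes. By \cite{El,EM}, $W$ is a Liouville cobordism to an overtwisted $S^3$.

The Liouville flow expands volume. So some trajectory from $S^1\times S^2$ reaches $S^3$, and so do all trajectories from a small ball. Removing the trajectories from a smaller closed ball $O$ and completing, we obtain a compactly supported Liouville cobordism from $(S^1\times S^2)\setminus O$. By \cite{El} the contact structure of this manifold extends to one on $N_1$ which is homotopic with compact support, and hence isotopic, to the given one. So we can transplant the cobordism to $N_1$ and extend it by the symplectization.
\end{proof}

\begin{prop}\label{surgery}
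Let $X$ be a compact $8$-manifold whose boundary is connected and carries a fat sub-bundle. With a suitable framing one can attach
\begin{itemize}
\item[(a)] a $2$-handle along any homotopy class of loops in $\partial X$,
\item[(b)] a $3$-handle along any class in $\pi_2(\partial X)$ on which $w_2(\cQ)$ vanishes,
\end{itemize}
so that the new boundary carries a fat sub-bundle. The values of $w_2(\cQ)$ on the $2$ spheres coming from $\partial X$ do not change.
\end{prop}

\begin{proof}
For (a) we apply Lemma \ref{normal form} to a horizontal circle, and Proposition \ref{gluing} to a Weinstein $2$-handle. For (b), Lemmas \ref{spheres}, \ref{three handle} and Proposition \ref{gluing} give the required $3$-handle together with a $1$-handle. We cancel the latter by applying (a) to a loop which runs over it once. Apart from $C^0$-small changes, each step modifies the sub-bundle only in a tubular neighborhood of a sphere of dimension at most $2$. Any $2$ sphere can be moved off such a neighborhood, which proves the last assertion.
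\end{proof}

\section{Chains in the standard $7$ sphere}

We write $\mathbb{H}=\C\oplus\C\bj$, and identify a point $q$ of the unit ball $D^8\subset\mathbb{H}^2$ with the right quaternionic line through $v=(1,q)$. Let $J=\mathrm{diag}(-1,1,1)$. Then $S^7$ is the set of null lines of $v^*Jv$, and its standard fat sub-bundle is $\{v^*J\,dv=0\}$. The connected group $\mathrm{Sp}(2,1)$ acts on $D^8$ and preserves this sub-bundle. It contains $\mathrm{Sp}(2)$ and the right multiplications $q\mapsto q\lambda$, $|\lambda|=1$. We use the Kor\'anyi metric on $S^7$, given by
\[
d_K(q,q')^2=|1-q^*q'|=\frac{|v^*Jv'|}{|v_0|\,|v_0'|}\ \ge\ \frac12|q-q'|^2 .
\]
The middle expression shows that the elements of a compact subset of $\mathrm{Sp}(2,1)$ are uniformly bi-Lipschitz for $d_K$.

Let $\Delta=D^8\cap\C^2$. A {\it chain} is an oriented $3$ sphere $g(\partial\Delta)$, together with a choice of $g\in\mathrm{Sp}(2,1)$.

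\subsection{The complement of a chain}

Let $\Omega\subset\C^2$ be open, and let $\psi(z,p)$ be a real function on $\Omega\times(\C^2\setminus0)$ with $\psi(z,cp)=\psi(z,p)+\log|c|^2$ for $c\in\C^*$. The equations
\begin{equation}\label{potential}
\im\partial\psi=0,\qquad p\cdot dz=p_1dz_1+p_2dz_2=0
\end{equation}
define a sub-bundle on $\Omega\times S^3=\Omega\times(\C^2\setminus0)/\R_+$. It projects isomorphically to the holomorphic contact planes $\{p\cdot dz=0\}$ of $\Omega\times\C P^1$. We call $\psi$ {\it positive} if $d\im\partial\psi=i\partial\bar\partial\psi$ is positive on these planes. In this case \eqref{potential} is fat by Lemma \ref{criterion}. The regularized maximum of two positive functions is positive, since its Levi form is at least a convex combination of theirs.

For $|z|<1$ and $p\ne0$ let $\Phi(z,p)\in S^7$ be the line through $v=x+y\bj$, where
\[
x=\frac{(1,z)}{\sqrt{1-|z|^2}},\qquad
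y=\frac{(\overline{p\cdot z},\,\bar p)}{\sqrt{|p|^2-|p\cdot z|^2}} .
\]
For $0<\ep\le1/2$ we put $\Delta_\ep=\{|z|^2\le1-\ep^2\}$ and $U_\ep=S^7\setminus\Phi(\mathrm{int}\,\Delta_\ep\times S^3)$.

\begin{lem}\label{complement}
{\rm (i)} $\Phi$ is a diffeomorphism from $\{|z|<1\}\times S^3$ to $S^7\setminus\partial\Delta$. It pulls the standard sub-bundle back to \eqref{potential} with the positive function
\[
\psi_0=\log\bigl(|p|^2-|p\cdot z|^2\bigr)-\log\bigl(1-|z|^2\bigr).
\]

{\rm (ii)} The tube $U_\ep$ lies within $d_K$-distance $2\ep$ of $\partial\Delta$.

{\rm (iii)} The restriction of $\Phi$ to $\Delta_\ep\times S^3$ extends to a diffeomorphism from $\Delta_\ep\times D^4$, with rounded corners, to $D^8$. The image of $\partial\Delta_\ep\times0$ is homotopic to $\partial\Delta$ in $U_\ep$.
\end{lem}

\begin{proof}
(i) We have $x^*Jx=-1$, $y^*Jy=1$ and $y^*Jx=0$. For any null vector $v=x+y\bj$ with $x,y\in\C^3$,
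\[
v^*J\,i\,v=(x^*Jx-y^*Jy)\,i+2i\,(x^*Jy)\,\bj .
\]
This vanishes exactly when $x,y$ span a complex null line, that is, on $\partial\Delta$. Elsewhere it can be made equal to $-2i$ by multiplying $v$ from the right with a quaternion, which is unique up to a unit complex factor. The condition $x_0>0$ fixes this factor, and we obtain a smooth inverse of $\Phi$. Furthermore
\[
v^*J\,dv=i\im(x^*Jdx-y^*Jdy)-2\,\overline{y^*Jdx}\;\bj .
\]
The first term is $i\im\partial\psi_0$, and $y^*Jdx$ is a positive multiple of $p\cdot dz$. Since the standard sub-bundle is fat, $i\partial\bar\partial\psi_0$ is definite on the contact planes. It is positive along $\C P^1$, so $\psi_0$ is positive.

(ii) Let $1-|z|^2\le\ep^2$, so that $|v_0|\ge x_0\ge1/\ep$. The vector $v'=x+e^{it}y$ represents a point of $\partial\Delta$, and $|v_0'|\ge x_0$ for suitable $t$. Since $|v^*Jv'|=\sqrt2$, we get $d_K^2\le\sqrt2\,\ep^2$.

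(iii) For $|p|=1$ we have $\Phi(z,p)=\bar p\,\bj+z+\bar p\,(p\cdot z)+O(|z|^2)$, and the linear map $z\mapsto z+\bar p\,(p\cdot z)$ is positive definite. So $\Phi$ is a tubular neighborhood of the great sphere $S^7\cap\C^2\bj$ whose framing is homotopic to the constant one. The assertion follows from the uniqueness of tubular neighborhoods.
\end{proof}

We orient $D^8$ by (iii) and the complex orientation of $\Delta_\ep\times D^4$. A finite system $L$ of chains $g_\nu(\partial\Delta)$ has {\it width} $\ep$ if the tubes $g_\nu(U_\ep)$ are disjoint. We denote by $\ell(L)$ the sum of the linking numbers of all unordered pairs in $L$.

\subsection{Gluing along chains}

For $n\ge1$ let $V_n=T^*(\C P^2)\otimes\mathcal{O}(-n)$. In terms of the hyperplane class, $c_1(V_n)=-(2n+3)$ and $c_2(V_n)=n^2+3n+3$. Since $p_1=c_1^2-2c_2$, we obtain
\begin{equation}\label{numbers}
c_2(V_n)=\tfrac12\,p_1\bigl(T(\C P^2)\oplus V_n\bigr)=P(n):=n^2+3n+3 .
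\end{equation}

\begin{prop}\label{caps}
There is a constant $C$ with the following property. Let $L_1,\dots,L_m$ be systems of $r_j\ge1$ chains of width $\ep_j$, all the tubes being disjoint, and let $n_j$ be positive even integers with
\begin{equation}\label{cost}
n_j^2\ \ge\ C\,r_j\,\ep_j^{-4}\log^2(1/\ep_j).
\end{equation}
Then there are a compact oriented $8$-manifold $X$, built from handles of index at most $4$, and immersions $f_j:\C P^2\to X$ such that:
\begin{itemize}
\item[(i)] $X$ is homotopy equivalent to the wedge of these $m$ copies of $\C P^2$ and some circles;
\item[(ii)] the classes $x_j=f_{j*}[\C P^2]$ satisfy $\frac12p_1(x_j)=P(n_j)$ and $x_j\cdot x_j=P(n_j)+2\ell(L_j)$, and for $i\ne j$ the product $x_i\cdot x_j$ is the total linking number of $L_i$ with $L_j$;
\item[(iii)] $\partial X$ carries a fat sub-bundle, and the image of a line under $f_j$ is homotopic to a sphere in $\partial X$ on which $w_2(\cQ)$ vanishes.
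\end{itemize}
\end{prop}

\begin{proof}
We omit the index $j$. The logarithm of the squared Fubini-Study norm on $V_n$ and the tautological form define a sub-bundle on $\mathbb{S}(V_n)$ as in \eqref{potential}. Write the affine coordinate centered at a point of $\C P^2$ as $sz$, with a constant $0<s\le1$. Up to an additive constant the potential is
\[
\psi_1=\log\bigl(|p|^2+s^2|p\cdot z|^2\bigr)+(n+1)\log\bigl(1+s^2|z|^2\bigr).
\]
This function is positive, so the sub-bundle is fat. Its quotient $\cQ$ is the pull-back of $\R\oplus\mathcal{O}(-n)$, and $w_2(\cQ)=0$ because $n$ is even.

Define $s$ by $ns^2\ep^2=4\log(8/\ep^2)$. If $C$ is large, then by \eqref{cost} $s^{-4}$ is at least a large multiple of $r$. So $\C P^2$ contains $r$ disjoint balls $\{|z|\le1\}$ which miss a fixed line. In each of them consider the shell $\ep^2/2\le1-|z|^2\le\ep^2$. There
\[
0\le\psi_0-\log|p|^2\le\log(2/\ep^2).
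\]
The first term of $\psi_1$ lies between $\log|p|^2$ and $\log|p|^2+\log2$. The second term increases across the shell by at least $ns^2\ep^2/4=\log(8/\ep^2)$. So after adding a constant to $\psi_1$ we have $\psi_1<\psi_0$ on the inner boundary and $\psi_1>\psi_0$ on the outer boundary. On the shell we use their regularized maximum. This gives a fat sub-bundle on $\mathbb{S}(V_n)$ over the complement $S$ of the interiors of the $r$ balls $\Delta_\ep$, and near $\partial S$ it is defined by $\psi_0$.

We glue the disc bundle of $V_n|_S$ to $D^8$, identifying the $\nu$-th copy of $\partial\Delta_\ep\times D^4$ with $g_\nu(U_\ep)$ by Lemma \ref{complement} (iii). Doing so for each system we obtain $X$. By Lemma \ref{complement} (i) the sub-bundles fit together on $\partial X$. Sections of $\mathbb{S}(V_n)$ over the fixed line give (iii).

The inclusion of the disc bundle of $V_n|_S$ extends to an orientation preserving immersion of the whole disc bundle of $V_n$ into $X$, which maps each $\Delta_\ep\times D^4$ onto $D^8$. Let $f$ be its restriction to the zero section. The normal bundle of $f$ is $V_n$, and the discs $\Delta_\ep\times0$ meet in $D^8$ according to the linking numbers of the chains. With \eqref{numbers} this proves (ii). Collapsing $D^8$ shows that $X$ is homotopy equivalent to a wedge of copies of $\C P^2$, each with finitely many points identified. This proves (i). Finally, handle decompositions of the manifolds $S$ relative to $\partial S$ give one of $X$ with indices at most $4$.
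\end{proof}

\subsection{Chains with a large linking number}

To obtain a small self-intersection number in Proposition \ref{caps} we need $\ell(L)\approx-n^2/2$. So $|\ell(L)|$ must exceed the right hand side of \eqref{cost}. This is possible because linking numbers can grow faster than the cost of the tubes, a phenomenon known for thick links in $\R^3$ \cite{CKS}.

\begin{lem}\label{packing}
For each neighborhood $O$ of $\partial\Delta$ there is $c>0$ such that for small $\ep$ there is a system of chains $N_{b,t}$ of width $c\ep$ with the following properties. The index $b$ takes $\lfloor c\ep^{-4}\rfloor$ values and $t$ takes $\lfloor c\ep^{-1}\rfloor$ values. Each chain is isotopic to $\partial\Delta$ in $O$. Two of them have linking number $0$ if their indices $b$ differ, and $\pm1$ otherwise.
\end{lem}

\begin{proof}
For $b\in\C^2$ put
\[
g_b=\exp\left(\begin{pmatrix}0&-{}^tb\\ b&0\end{pmatrix}\bj\right)\in\mathrm{Sp}(2,1).
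\]
For $z\in\Delta$ we have $g_b(z)=z+(b+zz^*b)\bj+O(|b|^2)$, and $b\mapsto b+zz^*b$ is injective. So for small $b_0$ the map $(z,b)\mapsto g_b(z)$ embeds $\Delta\times\{|b|\le b_0\}$, and
\[
|g_b(z)-g_{b'}(z')|\ge c_1|b-b'| .
\]
Let $N_{b,t}$ be the boundary of the disc $g_b(\Delta e^{t\bj})$, where
\[
b\in\ep\Z^4,\quad|b|\le b_0,\qquad t\in\ep^2\Z,\quad0\le t\le c_2\ep .
\]
If $c_2$ is small, discs with different $b$ have Euclidean distance at least $c_1\ep/2$. In particular their boundaries are unlinked. Discs with the same $b$ meet transversally in one point, and for $z,z'\in\partial\Delta$
\[
d_K(ze^{t\bj},z'e^{t'\bj})^2=|e^{(t-t')\bj}-z^*z'|\ge|\sin(t-t')| .
\]
So any two of the chains have $d_K$-distance at least $c_3\ep$, and Lemma \ref{complement} (ii) gives the width. If $b_0$ and $\ep$ are small, the chains are isotopic to $\partial\Delta$ in $O$.
\end{proof}

There are pairs of disjoint chains with linking number $+1$, and pairs with linking number $-1$. Indeed, with $\lambda=(1+\bj)/\sqrt2$ consider the images of $\C^2$ under
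\[
(z_1,z_2)\mapsto(z_1,z_2)\lambda\qquad\text{and}\qquad(z_1,z_2)\mapsto(z_1,\bj z_2)\lambda .
\]
Their components in $\C^2\bj$ are $(z_1,z_2)\bj/\sqrt2$ and $(z_1,\bar z_2)\bj/\sqrt2$. So both planes are transverse to $\C^2$, with opposite signs. A dilation in $\mathrm{Sp}(2,1)$ moves such a pair into any given open ball of $S^7$.

\begin{prop}\label{linking}
For each open ball $O\subset S^7$ there is a constant $C$ such that every integer $l$ with $|l|\ge C$ equals $\ell(L)$ for a system $L$ of at most $C|l|^{1/2}$ chains, of width $|l|^{-1/10}/C$, whose tubes lie in $O$.
\end{prop}

\begin{proof}
Fix three pairs of each sign in six disjoint balls inside $O$. Chains in different balls are unlinked. We apply Lemma \ref{packing} in small disjoint neighborhoods of these twelve chains, with a common constant $c$. Put $R_0=\lfloor c\ep^{-4}\rfloor$ and $R=R_0\lfloor c\ep^{-1}\rfloor$. We take $\ep=c'|l|^{-1/10}$, where $c'$ is so small that $R^2\ge|l|$.

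Choose a pair with the sign of $l$. Take all $R$ chains near its first member and $\lfloor|l|/R\rfloor$ chains near its second member. The linking number between the two groups is $l+O(R)$, and the linking numbers within the groups add up to $O(R\ep^{-1})=O(\ep^{-6})$. It remains to add an integer $l'=O(\ep^{-6})$.

For large $|l|$ we have $|l'|\le R_0^2$, so $|l'|=R_0r+r'$ with $0\le r,r'\le R_0$. We use two further pairs with the sign of $l'$, and only chains with $t=0$. Near the members of one pair we take $R_0$ and $r$ chains, and near those of the other $1$ and $r'$ chains. There is no linking within these groups, so they contribute exactly $l'$. Altogether we have used $O(\ep^{-5})$ chains of width $c\ep$.
\end{proof}

\section{A fat co-dimension $3$ sub-Riemannian structure on the exotic $7$ spheres}

The oriented homotopy $7$ spheres form a cyclic group of order $28$ under connected sum \cite{KM}. Oriented vector bundles of rank $4$ over $S^4$ are classified by the Euler number and by $\frac12p_1$, which can be any two integers of the same parity. For odd $k$ let $Z_k$ be the disc bundle with Euler number $1$ and $\frac12p_1=k$. Its boundary is a homotopy sphere \cite{Mi}. The sphere $\partial Z_1$ is standard, and $\partial Z_3$ is the Gromoll-Meyer sphere \cite{GM}.

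Let $M$ be a closed simply connected spin $7$-manifold and $G=H_2(M)$. The map $M\to K(G,2)$ which induces the identity on $H_2$ defines a bordism class $[M]\in\Omega_7^{\mathrm{Spin}}(K(G,2))$. Our main theorem is the following.

\begin{thm}\label{main}
Let $M$ be a closed simply connected spin $7$-manifold with $[M]=0$. Then $T(M)$ has a fat sub-bundle of co-dimension $3$. In particular:
\begin{itemize}
\item[(i)] all $28$ homotopy $7$ spheres, and more generally all closed $2$-connected $7$-manifolds, carry a fat sub-bundle of co-dimension $3$;
\item[(ii)] a closed simply connected $7$-manifold with torsion free $H_2$ carries a fat sub-bundle of co-dimension $3$ if and only if it is spin.
\end{itemize}
\end{thm}

We prove it in the next section, by comparing a coboundary of $M$ with the manifolds of Proposition \ref{caps}.

\section{Proof of the main Theorem}

\subsection{A lemma on handlebodies}

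We call a compact spin $8$-manifold $X$ {\it special} if $X$ and $\partial X$ are non-empty, connected and simply connected, $H_3(X)=0$, $H_4(X)$ is free, and $H_k(X)=0$ for $k>4$. Its {\it invariants} are the groups $G=H_2(X)$ and $H_4(X)$, the intersection form on $H_4(X)$, and the homomorphisms
\[
p_X=\tfrac12p_1:H_4(X)\to\Z,\qquad c_X:H_4(X)\to H_4(K(G,2)).
\]
By the Wu formula, $x\cdot x\equiv p_X(x)\bmod2$. For $a\in G$ let $\langle a\rangle\in H_4(K(G,2))$ be the image of $[\C P^2]$ under the map which sends a line to $a$. The group $H_4(K(G,2))$ is Whitehead's group $\Gamma(G)$, and it is generated by these elements \cite{Wh}.

The next lemma is a routine application of the handlebody theory of Smale and Wall.

\begin{lem}\label{classification}
Special manifolds with isomorphic invariants are diffeomorphic.
\end{lem}

\begin{proof}
Let $X,X'$ be the manifolds, and let $x_j$, $x_j'$ be corresponding bases of $H_4$. By \cite{Sm}, $X$ is obtained by attaching $4$-handles representing the $x_j$ to a manifold $Y$ which has handles of index at most $3$ and is a Moore space $M(G,2)$. The same holds for $X'$ with a manifold $Y'$. Being spin, $Y$ and $Y'$ are stably parallelizable. Thickenings of a $3$-complex in dimension $8$ are classified by their stable tangent bundles \cite{Wa}. So we may assume that $Y=Y'$, compatibly with the orientations and with the identification of $H_2$.

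Now $\pi_3(\partial Y)\cong\pi_3(Y)\cong H_4(K(G,2))$, and the attaching sphere of the $j$-th handle represents $c_X(x_j)$. So corresponding attaching spheres are homotopic in $\partial Y$. The tracks of the homotopies may be taken to be immersed cylinders in $\partial Y\times[0,1]$. For $i\ne j$ their intersection number is $\pm(x_i\cdot x_j-x_i'\cdot x_j')=0$. Since $\partial Y$ is simply connected, we can make them embedded and disjoint by adding local double points and applying the Whitney trick. Concordance implies isotopy in co-dimension at least $3$ \cite{Hu}, so we may assume that the attaching spheres coincide.

The two framings of the $j$-th sphere differ by an element of $\pi_3(SO(4))$. Up to sign, the corresponding bundle over $S^4$ has Euler number $x_j\cdot x_j-x_j'\cdot x_j'=0$ and $\frac12p_1=p_X(x_j)-p_{X'}(x_j')=0$. So the framings agree.
\end{proof}

\subsection{Handlebodies with a fat boundary}

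\begin{prop}\label{realization}
Let $a_1,\dots,a_m$ generate an abelian group $G$, and let $(\lambda_{ij})$ be a symmetric integer $m\times m$ matrix with odd diagonal entries. For all sufficiently large even integers $n_1,\dots,n_m$ there is a special manifold $X$ with $H_2(X)=G$ such that $\partial X$ carries a fat sub-bundle and $H_4(X)$ has a basis $x_1,\dots,x_m$ with
\[
x_i\cdot x_j=\lambda_{ij},\qquad p_X(x_j)=P(n_j),\qquad c_X(x_j)=\langle a_j\rangle .
\]
\end{prop}

\begin{proof}
For each $i<j$ take $|\lambda_{ij}|$ pairs of chains whose linking number is the sign of $\lambda_{ij}$. Assign one member of each pair to $L_i$ and the other to $L_j$. We place all these pairs in disjoint balls of $S^7$, and reserve one further ball for each $j$. In that ball we add to $L_j$ a system given by Proposition \ref{linking} with
\[
l=\tfrac12\bigl(\lambda_{jj}-P(n_j)\bigr).
\]
This is an integer because $P$ takes odd values. For large $n_j$ the system $L_j$ has at most $Cn_j$ chains and width $n_j^{-1/5}/C$. The right hand side of \eqref{cost} is then $O(n_j^{9/5}\log^2n_j)$, so \eqref{cost} holds. Proposition \ref{caps} gives a manifold $X_0$ with the required intersection numbers and values of $\frac12p_1$.

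The manifold $X_0$ and those constructed from it below have handles of index at most $4$. Therefore their boundaries are connected and have the same $\pi_1$ and $\pi_2$ as the manifolds themselves. By Proposition \ref{surgery} (a) we attach $2$-handles along the circles of the wedge. The result is homotopy equivalent to a wedge of $m$ copies of $\C P^2$, and $w_2(\cQ)$ vanishes on the group $\pi_2=\Z^m$ of its boundary. By Proposition \ref{surgery} (b) we then attach $3$-handles, one after another, along a basis of the kernel of the map $\Z^m\to G$ given by the $a_j$.

The resulting manifold $X$ is simply connected with $H_2=G$ and $H_3=0$, and $H_4$ is freely generated by the $x_j$. Clearly $c_X(x_j)=\langle a_j\rangle$. The boundary carries a fat sub-bundle, so it is spin. Since $H^2(X;\Z_2)\to H^2(\partial X;\Z_2)$ is injective, $X$ is spin too.
\end{proof}

\subsection{Final part of the proof}

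Let $[M]=0$ and $K=K(G,2)$. By surgery below the middle dimension, $M$ bounds a spin manifold $X$ such that the map $M\to K$ extends to a $4$-connected map $X\to K$. Then $H_3(X)=H_3(K)=0$ and $c_X$ is surjective. The pair $(X,M)$ is $3$-connected, so $H^k(X)=0$ for $k\ge5$ by duality. Hence $X$ is special. It remains special under boundary connected sum with the manifolds $Z_k$. Each such summand adds an orthogonal basis vector $e$ with $e\cdot e=1$, $p_X(e)=k$ and $c_X(e)=0$. We use these sums to bring the invariants into the form of Proposition \ref{realization}.

{\it The map $c_X$.} Choose generators $a_1,\dots,a_r$ of $G$ such that the $\langle a_i\rangle$ generate $H_4(K)$, and classes $y_i$ with $c_X(y_i)=\langle a_i\rangle$. We add $r$ copies of $Z_1$, with generators $e_i$. This does not change the boundary. The vectors $e_i+y_i$ together with an old basis form a new basis. By subtracting combinations of the $e_i+y_i$ we move the old basis vectors into $\ker c_X$. So we have a basis $x_j$ with $c_X(x_j)=\langle a_j\rangle$, where $a_j=0$ for $j>r$.

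{\it The map $p_X$.} Let $n$ be a large multiple of $8$. Then $n'=(P(n)-11)/4$ is large and even, and
\[
P(n)-P(n'+2)+P(n')=P(n)-(4n'+10)=1 .
\]
Therefore $P(n)-p_X(x_j)$ is a sum of $1+3|p_X(x_j)|$ terms $\pm k$ with $k\in\{P(n),P(n'),P(n'+2)\}$, and the signs do not depend on $n$. For each term we add a summand $Z_k$, and we add its generator to $x_j$ with the corresponding sign. Then $p_X(x_j)=P(n)$, and $c_X(x_j)$ is unchanged. For each of these summands we add $27$ further copies of it, so that the boundary is again $M$.

Consider the basis formed by the new $x_j$ and the generators of these summands. The values of $p_X$ on it lie in $\{P(n),P(n'),P(n'+2)\}$. They are odd, and hence so is the diagonal of the intersection matrix. This matrix and the values of $c_X$ do not depend on $n$. So for large $n$ Proposition \ref{realization} gives a special manifold with the same invariants whose boundary carries a fat sub-bundle. By Lemma \ref{classification} this boundary is $M$. This proves the first assertion of Theorem \ref{main}.

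If $G$ is torsion free, then $K$ is a product of copies of $\C P^\infty$, and it is known that $\Omega_7^{\mathrm{Spin}}(K)=0$ (cf. \cite{Kr}). Indeed, the only term of total degree $7$ in the Atiyah-Hirzebruch spectral sequence is $H_6(K;\Z_2)$. The differentials $d_2$ into and out of it are dual to $Sq^2$, and $(H^*(K;\Z_2),Sq^2)$ is exact in positive degrees by the K\"unneth formula. We saw in $\S 2$ that the spin condition is necessary, so (ii) follows. Since $2$-connected manifolds are spin, (i) is a special case. \qed

\medskip

The natural complete statement would be that every closed spin $7$-manifold carries a fat sub-bundle of co-dimension $3$. We do not know whether this is true. Our construction produces boundaries of $8$-manifolds with handles of index at most $4$. It therefore does not reach the simply connected manifolds with $[M]\ne0$, or essential manifolds such as the torus $T^7$.

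\begin{thebibliography}{MP2}

\bibitem[BH]{BH} C. B\"ar and B. Hanke, {\it Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. {\bf 75} (2022), 1377--1415.

\bibitem[BFI]{BFI} W. Bauer, K. Furutani and C. Iwasaki, {\it A codimension 3 sub-Riemannian structure on the Gromoll-Meyer exotic sphere}, Differential Geom. Appl. {\bf 53} (2017), 114--136; arXiv:1608.02444.

\bibitem[Bi]{Bi} O. Biquard, {\it M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque {\bf 265} (2000).

\bibitem[CKS]{CKS} J. Cantarella, R. Kusner and J. Sullivan, {\it Tight knot values deviate from linear relations}, Nature {\bf 392} (1998), 237--238.

\bibitem[DR]{DR} A. Derdzi\'nski and A. Rigas, {\it Unflat connections in $3$-sphere bundles over $S^4$}, Trans. Amer. Math. Soc. {\bf 265} (1981), 485--493.

\bibitem[Di]{Di} D. Disney, {\it Step-2 sub-Riemannian structures on spin 7-manifolds and orbifold fibrations}, arXiv:2612.10867.

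\bibitem[Du]{Du} D. Duchemin, {\it Quaternionic contact structures in dimension 7}, Ann. Inst. Fourier {\bf 56} (2006), 851--885.

\bibitem[El]{El} Y. Eliashberg, {\it Classification of overtwisted contact structures on $3$-manifolds}, Invent. Math. {\bf 98} (1989), 623--637.

\bibitem[EM]{EM} Y. Eliashberg and E. Murphy, {\it Making cobordisms symplectic}, J. Amer. Math. Soc. {\bf 36} (2023), 1--29; arXiv:1504.06312.

\bibitem[FPZ]{FPZ} E. Fern\'andez, \'A. del Pino and W. Zhou, {\it The h-principle fails for prelegendrians in corank 2 fat distributions}, arXiv:2511.17780.

\bibitem[GM]{GM} D. Gromoll and W. Meyer, {\it An exotic sphere with nonnegative sectional curvature}, Ann. of Math. {\bf 100} (1974), 401--406.

\bibitem[Gr]{Gr} M. Gromov, {\it Partial differential relations}, Springer, 1986.

\bibitem[Hu]{Hu} J. F. P. Hudson, {\it Concordance, isotopy, and diffeotopy}, Ann. of Math. {\bf 91} (1970), 425--448.

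\bibitem[KM]{KM} M. Kervaire and J. Milnor, {\it Groups of homotopy spheres I}, Ann. of Math. {\bf 77} (1963), 504--537.

\bibitem[Kr]{Kr} M. Kreck, {\it On the classification of 1-connected 7-manifolds with torsion free second homology}, arXiv:1805.02391.

\bibitem[MP1]{MP1} J. Mart\'{\i}nez-Aguinaga and \'A. del Pino, {\it Convex integration with avoidance and hyperbolic $(4,6)$ distributions}, arXiv:2112.14632.

\bibitem[MP2]{MP2} J. Mart\'{\i}nez-Aguinaga and \'A. del Pino, {\it Classification of tangent and transverse knots in bracket-generating distributions}, arXiv:2210.00582.

\bibitem[Mi]{Mi} J. Milnor, {\it On manifolds homeomorphic to the $7$-sphere}, Ann. of Math. {\bf 64} (1956), 399--405.

\bibitem[Mo]{Mo} R. Montgomery, {\it A tour of subriemannian geometries, their geodesics and applications}, Math. Surveys Monogr. {\bf 91}, Amer. Math. Soc., 2002.

\bibitem[SW]{SW} Y. Shi and W. Wang, {\it On conformal qc geometry, spherical qc manifolds and convex cocompact subgroups of $\mathrm{Sp}(n+1,1)$}, arXiv:1509.05961.

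\bibitem[Sm]{Sm} S. Smale, {\it On the structure of manifolds}, Amer. J. Math. {\bf 84} (1962), 387--399.

\bibitem[St]{St} R. Strichartz, {\it Sub-Riemannian geometry}, J. Differential Geom. {\bf 24} (1986), 221--263; corrections, {\bf 30} (1989), 595--596.

\bibitem[Wa]{Wa} C. T. C. Wall, {\it Classification problems in differential topology IV. Thickenings}, Topology {\bf 5} (1966), 73--94.

\bibitem[We]{We} A. Weinstein, {\it Contact surgery and symplectic handlebodies}, Hokkaido Math. J. {\bf 20} (1991), 241--251.

\bibitem[Wh]{Wh} J. H. C. Whitehead, {\it A certain exact sequence}, Ann. of Math. {\bf 52} (1950), 51--110.

\end{thebibliography}

\end{document}
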